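# Undecidability and divergence for the master equation of a projective manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the Kodaira–Spencer algebra of a smooth projective variety over ℚ is formal, nor whether two such varieties have isomorphic deformation functors. We also construct two projective manifolds whose Kodaira–Spencer algebras are formal and quasi-isomorphic, although every isomorphism between their deformation functors diverges. All these varieties are rational, their automorphism groups have dimension one, and their Kuranishi spaces are quadratic cones. The main tool is a realization theorem: the derived moduli problem of any system of matrix equations, automorphisms included, is the deformation problem of a smooth projective variety.

## Introduction

The deformations of a compact complex manifold $X$ are the solutions of the master equation
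$$d\tau=\tfrac12[\tau,\tau]$$
in its Kodaira–Spencer algebra $KS_X$, taken up to gauge equivalence. For a Calabi–Yau manifold, Barannikov and Kontsevich [5] solve the equation by proving formality. Huebschmann and Stasheff [11] solve it in any dg Lie algebra $L$ of characteristic zero, at the price of infinitely many higher brackets on $H(L)$. Following [20], they describe the moduli space as a quotient $W_L/F$, where the miniversal space $W_L$ and the equivalence relation $F$ are given by formal power series in these brackets. They leave open how the invariant functions on the space of solutions compare with the coordinate ring supplied by the formal theory.

Two questions govern the use of this description. Can one tell whether the higher brackets are removable, that is, whether $L$ is formal? And does the formal description of $W_L/F$ determine the analytic one? For finite-dimensional $L$ concentrated in positive degrees, Artin approximation [2, 3] gives a positive answer to both; see Proposition 1.3. Alper, Hall and Rydh [1] extend the passage from formal to algebraic isomorphisms to stacks at points with linearly reductive stabilizer.

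We show that both answers are negative for projective manifolds with a single infinitesimal automorphism. By Theorem 4.2, *formality of $KS_X$ is undecidable for smooth projective varieties over ℚ*. So are quasi-isomorphism of Kodaira–Spencer algebras and isomorphism of ordinary deformation functors. By Theorem 4.3, *the formal moduli problem of a projective manifold does not determine the analytic one*, and the convergent invariant functions need not be dense in the formal coordinate ring. In the examples $W_L$ is always a quadratic cone, so the whole difficulty lies in $F$.

The proof has two parts. Theorem 2.2 realizes an arbitrary system of matrix equations by a Kodaira–Spencer algebra. Theorem 3.4 attaches to a linear partial differential equation a system whose dg Lie algebra is formal precisely when the equation has a power series solution.

Obstruction theories for formality are given in [12, 14], and its geometric consequences go back to [9]. See [15] for recent results on Kodaira–Spencer formality, and [4] for a setting in which a quadratic Kuranishi space forces formality. Encoding equations by incidences is an idea of von Staudt and Mnëv [18]. Vakil [21] used it to prescribe Kuranishi spaces up to smooth factors. That is not enough here, since we need the entire dg Lie algebra, including its part of degree zero. The comparison of deformations under blowing up goes back to Horikawa [10].

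The reduction of Hilbert's tenth problem to power series solutions, by means of the operators $x_i\partial/\partial x_i$, is due to Denef and Lipshitz [8]. Our contribution at that point is to obtain such operators from one nilpotent linear vector field on a quadratic cone. Manolescu and Rozenblyum [16] have shown, by other methods, that quasi-isomorphism of semifree noncommutative dg algebras is undecidable.

## 1. Master equation and formality

The ground field is ℚ, and we extend scalars to ℂ when convergence is discussed. Differentials have degree $+1$.

For a finite-dimensional $L_\infty$-algebra $L$, let $C(L)$ be its completed Chevalley–Eilenberg algebra. The generators dual to $L^i$ have degree $1-i$. The differential is $Q=Q_1+Q_2+\cdots$, where $Q_n$ takes generators to forms of order $n$. For a dg Lie algebra, $Q=Q_1+Q_2$. An $L_\infty$-morphism is a continuous local map of these dg algebras in the opposite direction. It is a quasi-isomorphism when its linear part is one.

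A dg Lie algebra $L$ with finite-dimensional cohomology has a *minimal model* $(C,Q)$, with $Q_1=0$, which is unique up to isomorphism. The recursive formulas of [11, Theorem 2.7] compute it. The part $Q_2$ is dual to the bracket of $H(L)$.

**Definition 1.1.** $L$ is *formal* if it is quasi-isomorphic to the graded Lie algebra $H(L)$. Equivalently, some automorphism of $C$ with identity linear part conjugates $Q$ to $Q_2$.

The following lemma is standard; cf. [12, 14].

**Lemma 1.2.** *If $L$ is formal and has a minimal model with $Q=Q_2+Q_n+Q_{n+1}+\cdots$, where $n\ge3$, then $Q_n=[Q_2,\xi]$ for some derivation $\xi$ of degree zero raising order by $n-2$.*

*Proof.* Let $\varphi Q\varphi^{-1}=Q_2$ with $\varphi=\exp(\xi+\cdots)$, where the lowest term $\xi$ raises order by $j\geq 1$. If $j<n-2$, then $[\xi,Q_2]=0$, and replacing $\varphi$ by $\exp(-\xi)\varphi$ increases $j$. Once $j\ge n-2$, compare the terms that raise order by $n-1$. ∎

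One may therefore try to remove $Q_3,Q_4,\dots$ in turn. Each step is a finite system of linear equations, and $L$ is formal exactly when no step fails. In particular, formality is unaffected by extension of the ground field.

**Proposition 1.3.** *Formality is decidable for finite-dimensional dg Lie algebras with $L^i=0$ for $i\le0$. If such an $L$ is formal, there is an $L_\infty$-quasi-isomorphism $H(L)\to L$ given by algebraic, hence convergent, power series.*

*Proof.* Let $x$ denote the generators of degree zero of $C(H(L))$. Each graded piece of this algebra is finite and free over $\mathbb Q[[x]]$. Its differential is $\mathbb Q[[x]]$-linear with polynomial entries. A morphism $C(L)\to C(H(L))$ is thus a solution in $\mathbb Q[[x]]$ of finitely many polynomial equations over $\mathbb Q[x]$. By [3, Theorem 1.10], any such solution agrees to first order with one in algebraic power series. This proves the second assertion.

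Algebraic power series can be enumerated by presenting them on étale neighborhoods of the origin, and polynomial identities among them can be checked. Search for an algebraic quasi-isomorphism, and run the procedure following Lemma 1.2 in parallel. Exactly one of the two stops. ∎

We use the theorem of Lurie [13] and Pridham [19]: in characteristic zero, there is an equivalence of ∞-categories $L\mapsto BL$ from dg Lie algebras to formal moduli problems, and $BL$ has tangent complex $L[1]$. In particular, $B$ preserves homotopy limits.

For a sheaf of Lie algebras $\mathcal L$, we regard $R\Gamma(\mathcal L)$ as a dg Lie algebra by Thom–Sullivan totalization. Homotopy limits of dg Lie algebras are computed on the underlying complexes. Hence $R\Gamma$ takes a fibre product $\mathcal L_1\times_{\mathcal L}\mathcal L_2$ to a homotopy fibre product whenever $\mathcal L_1\oplus\mathcal L_2\to\mathcal L$ is surjective.

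For $X$ smooth and projective, put $KS_X=R\Gamma(X,T_X)$. Over ℂ this is quasi-isomorphic to the Dolbeault algebra of $T_X$.

## 2. Matrix equations and Kodaira–Spencer algebras

**Definition 2.1.** A *matrix system* consists of

- finitely many non-zero finite-dimensional vector spaces $U_t$;
- finitely many unknown linear maps, each from some $U_t$ to some $U_{t'}$;
- finitely many equations, each an integral linear relation among composites of unknowns with a common source and target, identity maps being allowed;
- a chosen solution.

The equations form a polynomial map between two representations of $\Gamma=(\prod GL(U_t))/\mathbb G_m$. The *moduli problem* of the system is the formal neighborhood of the chosen solution in the stack quotient of the derived zero locus by $\Gamma$.

Two operations leave such a moduli problem unchanged. An equation which expresses one unknown through the others can be *eliminated* together with that unknown. If part of the data ranges, near the base point, over a single orbit, it can be *frozen* and the group replaced by the stabilizer.

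**Theorem 2.2.** *From a matrix system one can compute a smooth projective rational variety $X$ over ℚ such that $B(KS_X)$ is equivalent to the moduli problem of the system.*

We first replace equations by incidences. An *incidence system* consists of a product of Grassmannians $Z=\prod_a \mathrm{Gr}(d_a,V)$, with $0<d_a<\dim V$, a list of subvarieties
$$S_j=\{(\Lambda_a)\in Z:\ \Lambda_{a_j}\subset\Lambda_{b_j}\},\qquad d_{a_j}<d_{b_j},\quad 1\le j\le\kappa,$$
and a rational point $z$ lying on every $S_j$. Each $S_j$ is the transverse zero locus of the tautological section of $\mathrm{Hom}(\Lambda_{a_j},V/\Lambda_{b_j})$. The moduli problem of the incidence system is the formal neighborhood of $z$ in
$$[\,S_1\times_Z\cdots\times_ZS_\kappa\,/\,PGL(V)\,],$$
where the fibre products are derived.

**Lemma 2.3.** *From a matrix system one can compute an incidence system with the same moduli problem, in which $\kappa\ge4$ and two of the subspaces making up $z$ are distinct and of equal dimension.*

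*Proof.* We must take care never to impose a redundant incidence, since that would change the derived structure.

*Rows and columns.* Let $V=\bigoplus_i V_i$, where the summands are four copies of each $U_t$. Begin with one subspace of dimension $\dim V_i$ for each $i$, subject to no incidence and based at $V_i$. These subspaces lie in an open orbit. Freeze them. The group becomes $(\prod GL(V_i))/\mathbb G_m$.

All further subspaces will be of two kinds. A *column at $i$* is the image of a map $V_i\to V$ with blocks $a_l:V_i\to V_l$, where $a_i=1$. A *row at $j$* is the kernel of a map $V\to V_j$ with blocks $b_l:V_l\to V_j$, where $b_j=1$. The remaining blocks are equivariant coordinates on a chart of the Grassmannian. Columns have smaller dimension than rows. For $i\ne j$, the incidence of a column at $i$ with a row at $j$ is the single equation
$$\sum_l b_la_l=0\quad\text{in }\mathrm{Hom}(V_i,V_j).\tag{2.3.1}$$

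To *adjoin* a row or column means to add it with one incidence for each of its coordinate blocks, in such a way that the equations (2.3.1) determine these blocks successively. By elimination, this does not change the moduli problem.

Each $V_l$ is a column. Adjoin the rows $V^j=\bigoplus_{l\ne j}V_l$ by the incidences $V_l\subset V^j$. A block of a new row can now be set to zero by incidence with $V_l$, and a block of a new column by incidence with $V^l$.

*Recorded maps.* Let $i\ne j$, and let $\Phi:V_i\to V_j$ be a map depending on the data introduced so far. Call $\Phi$ *recorded* if the system contains the column at $i$ with $a_j=\Phi$ and all other coordinate blocks zero. We can then adjoin the row at $j$ with $b_i=-\Phi$ and all other coordinate blocks zero. Conversely, from this row we can adjoin the column. The zero map is recorded. Three operations are available.

(a) A new unknown $V_i\to V_j$ is introduced by adding a column at $i$ and setting all coordinate blocks except $a_j$ to zero.

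(b) An equation $\Phi=\Psi$ between recorded maps is imposed by the incidence of the column of $\Phi$ with the row of $\Psi$.

(c) Let $i,l,j$ be distinct, and let $\Phi:V_i\to V_l$, $\Psi:V_l\to V_j$ and $\Theta:V_i\to V_j$ be recorded. Then $\Theta+\Psi\Phi$ can be recorded, as follows. Using the columns of $\Theta$ and $\Psi$, adjoin the row at $j$ with $b_i=-\Theta$ and $b_l=-\Psi$. Using this row and the row of $\Phi$, adjoin the column at $i$ with $a_l=\Phi$ and $a_j=\Theta+\Psi\Phi$. Using this column, adjoin the row at $j$ with $b_i=-(\Theta+\Psi\Phi)$. In each case the coordinate blocks not mentioned are set to zero.

*Identifying the copies.* For each $U_t$, introduce unknown maps from the first copy to the other three, based at the identity. They lie in an open orbit. Freezing them reduces the group to $\Gamma$.

Write $1_{c'c}$ for the identity from copy $c$ to copy $c'$. For distinct $c,c'\ne1$, record $1_{c'c}$ by introducing an unknown $\Psi$ with the equation $\Psi\,1_{c1}=1_{c'1}$. Then record $1_{1c}$ by an unknown $\Psi$ with the equation $1_{c'1}\Psi=1_{c'c}$, for one choice of $c'$. In both cases the equation eliminates the new unknown.

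By composing with these identities, we can transport a recorded map to any pair of distinct summands of the appropriate types. Operation (c) then records arbitrary products and sums. Finally, introduce the unknowns of the matrix system by (a). Write each equation as an equality of two expressions with non-negative coefficients, record both sides, and impose the equation by (b). ∎

For smooth closed subvarieties $S,S',\dots$ of a smooth variety $Z$, write $T_Z\langle S,S',\dots\rangle$ for the sheaf of vector fields tangent to each of them. A field is tangent to a point when it vanishes there. Write $\mathcal N_S$ for the normal bundle of $S$.

**Lemma 2.4.** *Let $\beta:\widetilde Z\to Z$ be the blow-up along a smooth center $O$ of codimension at least two. Let $S\supsetneq O$ be a smooth irreducible subvariety, with strict transform $\widetilde S$. There is an exact sequence*
$$0\to T_Z\langle O,S\rangle\to T_Z\langle O\rangle\to I_O\mathcal N_S\to0,\tag{2.4.1}$$
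*and there are compatible identifications of sheaves of Lie algebras*
$$R\beta_*T_{\widetilde Z}=T_Z\langle O\rangle,\qquad R\beta_*T_{\widetilde Z}\langle\widetilde S\rangle=T_Z\langle O,S\rangle .$$

*Proof.* Choose local coordinates with $S=\{u=0\}$ and $O=\{u=v=0\}$. The fields $v_l\,\partial/\partial u_i$ are tangent to $O$ and generate $I_O\mathcal N_S$. This proves (2.4.1).

Let $D=\mathbb P(\mathcal N_O)$ be the exceptional divisor. The cokernel of $T_{\widetilde Z}\to\beta^*T_Z$ is the tautological quotient bundle on $D$. Its derived direct image is $\mathcal N_O$, which gives the first identification.

Next, $\mathcal N_{\widetilde S}=\beta^*\mathcal N_S(-D)$, so $R\beta_*\mathcal N_{\widetilde S}=I_O\mathcal N_S$. The second identification follows from (2.4.1). Both identifications respect brackets, since they are the identity away from $O$. ∎

*Proof of Theorem 2.2.* Take an incidence system as in Lemma 2.3, and put $\mathfrak g=\mathfrak{pgl}(V)$. Let
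$$\Delta=\{(\Lambda_a)\in Z:\ \Lambda_a\subset\Lambda_b\text{ whenever }d_a\le d_b\}.$$
This is a partial flag variety contained in every $S_j$, and $z\notin\Delta$. Since $\Delta\subsetneq S_j\subsetneq Z$, its codimension is at least two.

Let $Y$ be the blow-up of $Z$ along $\Delta\sqcup\{z\}$, and let $\widetilde S_j\subset Y$ be the strict transforms. Let $q_1,\dots,q_\kappa$ be the standard projective frame of $\mathbb P=\mathbb P^{\kappa-2}$. Define
$$X=\text{the blow-up of }Y\times\mathbb P\text{ along }\bigsqcup_j\widetilde S_j\times\{q_j\}.\tag{2.5}$$
The centers are smooth, disjoint and of codimension at least two. Thus $X$ is smooth, projective and rational, and its equations can be computed. We determine $KS_X$ in three steps.

*Step 1.* By Lemma 2.4, $KS_X$ is $R\Gamma$ of the sheaf of fields on $Y\times\mathbb P$ tangent to the centers. As an $\mathcal O$-module this sheaf is $\mathcal V\oplus\mathcal V'$. Here $\mathcal V$ consists of the fields along $Y$ whose restriction to $Y\times\{q_j\}$ is tangent to $\widetilde S_j$ for every $j$. The summand $\mathcal V'$ consists of the fields along $\mathbb P$ that vanish on the centers.

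The varieties $Y$ and $\widetilde S_j$ have $R\Gamma(\mathcal O)=\mathbb Q$. So $R\Gamma(\mathcal V')$ is the complex
$$H^0(\mathbb P,T_{\mathbb P})\to\bigoplus_jT_{q_j}\mathbb P .$$
It is acyclic, because the projective group acts simply transitively on frames. Hence $KS_X\simeq R\Gamma(\mathcal V)$.

The Lie subalgebra $\mathcal V$ is the fibre product of $T_Y\boxtimes\mathcal O_{\mathbb P}$ and $\prod_jT_Y\langle\widetilde S_j\rangle$ over $\prod_jT_Y$, the $j$-th factors being supported on $Y\times\{q_j\}$. Restriction to these fibres is surjective, and $R\Gamma(T_Y)\to R\Gamma(T_Y\boxtimes\mathcal O_{\mathbb P})$ is a quasi-isomorphism.

Put $S_0=Z$ and $L_j=R\Gamma(T_Z\langle\Delta,S_j,z\rangle)$ for $0\le j\le\kappa$. A second use of Lemma 2.4 gives
$$KS_X\simeq L_1\times^h_{L_0}\cdots\times^h_{L_0}L_\kappa .\tag{2.6}$$

*Step 2.* We claim that $\mathfrak g\to R\Gamma(T_Z\langle\Delta,S_j\rangle)$ is a quasi-isomorphism for every $j\geq 0$.

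The bundle $T_Z$ is a sum of bundles pulled back from the factors $\mathrm{Gr}(d_a,V)$. Both $Z$ and $\Delta$ fibre over each factor, and the fibres are products of flag varieties. So $R\Gamma(T_Z)\to R\Gamma(T_Z|_\Delta)$ is a quasi-isomorphism, and $I_\Delta T_Z$ is acyclic. It follows that
$$R\Gamma(T_Z\langle\Delta\rangle)\simeq R\Gamma(T_\Delta)\simeq\mathfrak g .$$
The last equivalence is the classical computation of the cohomology of the tangent bundle of a flag variety [6, 7]. This settles $j=0$.

For $j\ge1$, the bundle $\mathcal N_{S_j}$ is pulled back from the variety of flags $\Lambda_{a_j}\subset\Lambda_{b_j}$. Both $S_j$ and $\Delta$ fibre over this variety, again with products of flag varieties as fibres. Thus $I_\Delta\mathcal N_{S_j}$ is acyclic, and the claim follows from (2.4.1).

*Step 3.* Let $\mathfrak w_j$ be the Lie algebra of formal vector fields on $Z$ at $z$ that are tangent to $S_j$. Let $\mathfrak w_j^+$ be the subalgebra of those vanishing at $z$. View both as skyscraper sheaves. Then
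$$T_Z\langle\Delta,S_j,z\rangle=T_Z\langle\Delta,S_j\rangle\times_{\mathfrak w_j}\mathfrak w_j^+ .$$
Since $z\notin\Delta$, the first factor maps onto $\mathfrak w_j/\mathfrak w_j^+=T_zS_j$. Step 2 therefore gives
$$L_j\simeq\mathfrak g\times^h_{\mathfrak w_j}\mathfrak w_j^+,$$
compatibly with the maps $L_j\to L_0$.

The formal group $\exp\mathfrak w_j$ acts on the completion $\widehat S_j$ of $S_j$ at $z$. The orbit map $\exp\mathfrak w_j/\exp\mathfrak w_j^+\to\widehat S_j$ is an isomorphism on tangent complexes, and hence an equivalence. So $B\mathfrak w_j^+\simeq[\widehat S_j/\exp\mathfrak w_j]$. Pulling back along $B\mathfrak g\to B\mathfrak w_j$, we obtain
$$BL_j\simeq[\widehat S_j/\exp\mathfrak g].$$
The orbit maps are compatible with the inclusions $\mathfrak w_j\subset\mathfrak w_0$, so $L_j\to L_0$ corresponds to $S_j\subset Z$. Applying $B$ to (2.6) yields the moduli problem of the incidence system. ∎

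**Addendum 2.7.** *Over ordinary Artin rings, the equivalence of Theorem 2.2 is induced by an algebraic family of smooth projective varieties over a neighborhood of the chosen solution in the scheme of solutions.*

*Proof.* The subspaces of Lemma 2.3 depend polynomially on the solution. They define a moving point $z$ of $\bigcap S_j$ outside $\Delta$, and (2.5) can be performed in this family.

Over an Artin ring, each sheaf $T\langle\cdots\rangle$ above governs the deformations of a variety together with the indicated subvarieties. The maps of Step 3 correspond to moving $z$ while keeping $Z$, $\Delta$ and the $S_j$ constant. Those of Lemma 2.4 correspond to blowing up in families. The inclusion of $\mathcal V$ corresponds to keeping $\mathbb P$ and its frame constant. Their composite is therefore the construction just described. ∎

## 3. Differential equations and dg Lie algebras

Let $E$ and $F$ be vector spaces with bases $e_1,\dots,e_n$ and $f_1,\dots,f_n$. Let $B_0$ and $B_{ij}$, for $1\le i,j\le m$, be integral matrices $E\to F$, with $B_0$ invertible over ℚ. Put
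$$\mathcal D=B_0+\sum_{i,j}B_{ij}\,x_j\frac{\partial}{\partial x_i},\qquad g=\frac{f_1}{(1-x_1-\cdots-x_m)^2}.$$
We consider the equation
$$\mathcal Dh=g,\qquad h\in\mathbb Q[[x]]\otimes E.\tag{3.1}$$

To it we attach a matrix system on two spaces, $K=\mathbb Q$ and $U=\mathbb Q^2$. The unknowns are
$$\varepsilon,\ p_i,\ \nu_\mu:K\to U,\qquad \pi,\ \lambda:U\to K,\qquad f_\mu:K\to K,$$
where $1\le i\le m$ and $1\le\mu\le n$. We read $B_0e_\mu$ and $B_{ij}e_\mu$ as linear combinations of the unknowns $f_1,\dots,f_n$. The equations are
$$\begin{gathered}
\pi\varepsilon=0,\qquad \pi\nu_\mu=B_0e_\mu,\qquad \nu_\mu\pi p_i=\sum_jp_j\,(B_{ij}e_\mu),\\
\pi p_if_\mu=0,\qquad \lambda(\varepsilon-p_1-\cdots-p_m)=f_1 .
\end{gathered}\tag{3.2}$$
The chosen solution has $\varepsilon=(1,0)^t$, $\pi=(0,1)$, and all other unknowns zero.

Here $\Gamma=GL(U)$. The first equation is transverse at the base point, and its nearby solutions form one orbit. The stabilizer is the group $\mathbb G_a$ of upper triangular unipotent matrices. Freeze $\varepsilon$ and $\pi$, and use the second equation to eliminate the second coordinate of $\nu_\mu$. Write
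$$p_i=(x_i,y_i)^t,\qquad \nu_\mu=(e_\mu,B_0e_\mu)^t,\qquad \lambda=(\lambda_1,\lambda_2),$$
so that the $e_\mu$ now also denote coordinates. The group $\mathbb G_a$ acts through the derivation $N$ given by
$$Nx_i=y_i,\qquad Ne_\mu=B_0e_\mu,\qquad N\lambda_2=-\lambda_1,\qquad Ny_i=Nf_\mu=N\lambda_1=0 .$$

Put $\sigma_1=1-\sum x_i$ and $\sigma_2=-\sum y_i$. The remaining equations assert the vanishing of
$$r_{i\mu}=y_ie_\mu-\sum_jx_jB_{ij}e_\mu,\qquad Nr_{i\mu},\qquad y_if_\mu,\qquad r_0=\lambda_1\sigma_1+\lambda_2\sigma_2-f_1 .\tag{3.3}$$

Add a generator of degree $-1$ for each entry of this list, and let $\delta$ be the Koszul differential. Denote the generators belonging to $r_{i\mu}$ and $r_0$ by $\rho_{i\mu}$ and $\rho_0$. Let $N$ take $\rho_{i\mu}$ to the generator belonging to $Nr_{i\mu}$, and let it kill the other new generators. Then $N$ commutes with $\delta$. Finally add a generator $\eta$ of degree $1$, and set
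$$Q=\delta+\eta N,\qquad Q\eta=0 .$$

This differential has only linear and quadratic terms. It therefore defines a finite-dimensional nilpotent dg Lie algebra $L_{\mathcal D}$, concentrated in degrees $0,1,2$, with $\dim L_{\mathcal D}^0=1$. By construction, $BL_{\mathcal D}$ is the moduli problem of (3.2).

To find the minimal model, replace the coordinates $\lambda_1,\lambda_2$ by $r_0$ and $s=-\lambda_2/\sigma_1$. Since $N\sigma_1=\sigma_2$, we have
$$Ns=\frac{\lambda_1\sigma_1+\lambda_2\sigma_2}{\sigma_1^2}=\frac{r_0+f_1}{\sigma_1^2}.$$
Dividing by the contractible pair $\rho_0,r_0$ leaves a minimal model $(C,Q)$ in which
$$Qs=\eta g.$$
On every other generator, $Q$ is quadratic and does not involve $s$.

The miniversal space has complete local ring
$$R=\mathbb Q[[x,y,e,f,s]]\,/\,(r_{i\mu},\,Nr_{i\mu},\,y_if_\mu),$$
so it is a quadratic cone. The derivation $N$ acts on $R$, with $Ns=g$. Its linear part $N_0$ differs from $N$ only in that $N_0s=f_1$. Thus $N_0$ kills the linear form
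$$\ell=s-B_0^{-1}f_1,\qquad\text{where } B_0^{-1}f_1\in E .$$

**Theorem 3.4.** *The following are equivalent:*

(i) *$L_{\mathcal D}$ is formal;*

(ii) *some $u\in R$ with $Nu=0$ has linear part $\ell$;*

(iii) *equation (3.1) has a formal power series solution.*

*Proof.* For $h=\sum h_\mu(x)e_\mu$, the definitions give
$$Nh=\mathcal Dh+\delta\varrho_h,\qquad\text{where }\varrho_h=\sum_{i,\mu}\frac{\partial h_\mu}{\partial x_i}\,\rho_{i\mu}.\tag{3.4.1}$$

(iii) ⇒ (i). Let $h$ be a solution. By (3.4.1) and $\eta^2=0$,
$$Q(h+\eta\varrho_h)=\eta\,(Nh-\delta\varrho_h)=\eta g .$$
Hence $s-h-\eta\varrho_h$ is closed. Take it as a generator in place of $s$. The differential becomes purely quadratic.

(i) ⇒ (ii). Let $\varphi:(C,Q_2)\to(C,Q)$ be an isomorphism with identity linear part. Since $Q_2\ell=0$, the element $\varphi(\ell)$ is closed. It has degree zero, so it has the form $u+\eta\varrho$. Here $u$ is a power series in the coordinates, and $\varrho$ is linear in the generators of degree $-1$. Closedness means $Nu=\delta\varrho$, so $Nu=0$ in $R$. The linear part of $u$ is $\ell$.

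(ii) ⇒ (iii). Give $e,f,s$ weight one and $x,y$ weight zero. The relations of $R$ have weight one, and $N$ preserves weights. The part of $R$ of weight one is $\mathbb Q[[x,y]]\,s\oplus M$, where $M$ is the $\mathbb Q[[x,y]]$-module with generators $e_\mu,f_\mu$ and relations $r_{i\mu}=y_if_\mu=0$. The relations $Nr_{i\mu}=0$ follow from these.

We have
$$M=\mathbb Q[[x]]\otimes(E\oplus F),$$
where $y_i$ acts as $\sum_jx_jB_{ij}$ on the first summand and as zero on the second. Indeed, the relations show that the right side spans $M$. Conversely, the indicated operators have zero products and satisfy the relations. On $M$, the derivation $N$ kills the second summand, and by (3.4.1) it acts on the first as $\mathcal D$.

Write the weight one part of $u$ as $a(x,y)s-h+h'$, with $h\in\mathbb Q[[x]]\otimes E$ and $h'\in\mathbb Q[[x]]\otimes F$. Then $a(0,0)=1$, and $Nu=0$ gives
$$Na=0,\qquad \mathcal Dh=ag .$$
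The terms of $Na=\sum y_i\,\partial a/\partial x_i$ that are linear in $y$ show that $a(x,0)$ is constant. So $a(x,0)=1$. Since each $y_i$ kills $g$, we obtain $\mathcal Dh=g$. ∎

The proof works equally over ℂ.

**Addendum 3.5.** *The element $u$ in* (ii) *can be represented by a convergent power series if and only if (3.1) has a convergent solution. The same holds for algebraic power series.*

*Proof.* A solution $h$ gives $u=s-h$. Conversely, the solution found above has components $h_\mu=-\partial u/\partial e_\mu$, evaluated at $y=e=f=s=0$. ∎

## 4. Deformation theory

Let $X_{\mathcal D}$ be the variety which Theorem 2.2 attaches to (3.2). Let $X'_{\mathcal D}$ be the variety attached to the system whose last equation is replaced by $\lambda\varepsilon=f_1$. For that system the computation of Section 3 applies with $\sigma_1=1$ and $\sigma_2=0$, and gives the minimal model $(C,Q_2)$. Thus
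$$KS_{X_{\mathcal D}}\simeq L_{\mathcal D},\qquad KS_{X'_{\mathcal D}}\simeq H(L_{\mathcal D}).$$
Both varieties have $h^0(T)=1$ and $H^i(T)=0$ for $i\ge3$. For an Artin local ring $A$ with maximal ideal $\mathfrak m_A$, their sets of deformations are, respectively,
$$\mathrm{Hom}(R,A)/\exp(\mathfrak m_AN)\qquad\text{and}\qquad\mathrm{Hom}(R,A)/\exp(\mathfrak m_AN_0).$$

By Addendum 2.7, the formal families over $R$ are completions of analytic families over the germ $W$ of the cone that defines $R$. They are formally semiuniversal. Their classifying maps to the Kuranishi spaces are therefore isomorphisms on completions, and hence isomorphisms. So $W$ is the Kuranishi space of both varieties.

**Definition 4.1.** A *formal invariant* of $X$ is a natural transformation $\mathrm{Def}_X(A)\to\mathfrak m_A$. It is *convergent* if its value on the Kuranishi family is a convergent function. Let $I(X)\subset H^1(X,T_X)^*$ be the space of linear parts of formal invariants.

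Together with the constants, the formal invariants make up the formal coordinate ring of the moduli space $W/F$; compare [11, Section 4]. For $X_{\mathcal D}$ and $X'_{\mathcal D}$, they are the elements of $\mathfrak m_R$ killed by $N$ and by $N_0$ respectively.

Since $N_0$ is homogeneous, $I(X'_{\mathcal D})$ is the space of linear forms killed by $N_0$. Each of these forms is itself a convergent invariant of $X'_{\mathcal D}$. Moreover,
$$I(X_{\mathcal D})\subset I(X'_{\mathcal D}),\qquad \ell\in I(X'_{\mathcal D}).\tag{4.1.1}$$

**Theorem 4.2.** *From a polynomial $P\in\mathbb Z[t_1,\dots,t_m]$ with $P(0)\ne0$ one can compute smooth projective rational varieties $X$ and $X'$ over ℚ, with $h^0(T)=1$ and with the same quadratic cone as Kuranishi space, such that the following are equivalent:*

(i) *$P$ has no zero in non-negative integers;*

(ii) *$KS_X$ is formal;*

(iii) *$KS_X$ and $KS_{X'}$ are quasi-isomorphic;*

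(iv) *the functors $\mathrm{Def}_X$ and $\mathrm{Def}_{X'}$ are isomorphic.*

*Consequently each of the properties* (ii), (iii), (iv) *is undecidable, whether it is taken over ℚ or over ℂ.*

*Proof.* Index the bases of $E$ and $F$ by the monomials $\mu$ in $t$ of degree at most $\deg P$, with the constant monomial first. Write $P=\sum c_\mu\mu$. For each $\mu\ne1$, choose a factorization $\mu=t_{i(\mu)}\mu'$. Put $B_{ij}=0$ for $i\neq j$, and define $B(\alpha)=B_0+\sum_i\alpha_iB_{ii}$ by
$$B(\alpha)e_1=\sum_\mu c_\mu f_\mu,\qquad B(\alpha)e_\mu=f_\mu-\alpha_{i(\mu)}f_{\mu'}\quad(\mu\ne1).$$

The relations of the second kind say that $f_\mu=\mu(\alpha)f_1$ in the cokernel of $B(\alpha)$. This cokernel is thus generated by $f_1$, with the single relation $P(\alpha)f_1=0$. Hence $f_1$ lies in the image of $B(\alpha)$ exactly when $P(\alpha)\ne0$. In particular, $B_0$ is invertible.

For $e\in E$ we have $\mathcal D(x^\alpha e)=x^\alpha B(\alpha)e$. Also,
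$$g=\sum_{\alpha\in\mathbb N^m}\frac{(|\alpha|+1)!}{\alpha!}\,x^\alpha f_1,$$
and none of these coefficients vanishes. So (3.1) is solvable if and only if (i) holds.

Take $X=X_{\mathcal D}$ and $X'=X'_{\mathcal D}$. By Theorem 3.4, conditions (i), (ii) and (iii) are equivalent, and (iii) implies (iv). If (i) fails, then $\ell\notin I(X)$ by Theorem 3.4. Now (4.1.1) gives $\dim I(X)<\dim I(X')$, so (iv) fails.

By the theorem of Davis, Putnam, Robinson and Matiyasevich [17], no algorithm decides (i). Excluding the polynomials with $P(0)=0$ does not affect this. ∎

**Addendum 4.2.1.** *Formality is undecidable for nilpotent dg Lie algebras $L=L^0\oplus L^1\oplus L^2$ over ℚ of one fixed finite dimension, with $\dim L^0=1$.*

*Proof.* Condition (i) is already undecidable for the specializations of one polynomial with an integer parameter [17]. Use the same set of monomials for all of them. ∎

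Thus the decidability in Proposition 1.3 is lost as soon as $L^0$ has dimension one.

We turn to convergence. Call a morphism $\mathrm{Def}_X\to\mathrm{Def}_{X'}$ *convergent* if it is induced by a holomorphic map between the Kuranishi spaces. Any isomorphism between the germs of the analytic moduli stacks induces a convergent isomorphism.

**Theorem 4.3.** *There are smooth projective rational varieties $X$ and $X'$ over ℚ, with $h^0(T)=1$ and with isomorphic Kuranishi spaces, such that:*

(i) *$KS_X$ and $KS_{X'}$ are formal and quasi-isomorphic, so that $\mathrm{Def}_X\cong\mathrm{Def}_{X'}$;*

(ii) *some formal invariant of $X$ agrees to first order with no convergent invariant;*

(iii) *no isomorphism $\mathrm{Def}_X\to\mathrm{Def}_{X'}$ is convergent.*

*Proof.* Take $n=1$, $m=2$ and
$$\mathcal D=1+x_1\frac{\partial}{\partial x_2},$$
and put $X=X_{\mathcal D}$ and $X'=X'_{\mathcal D}$. The operator $\mathcal D$ is unipotent on the polynomials of each degree. So (3.1) has exactly one formal solution, namely
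$$h=\sum_{j\ge0}\frac{(-1)^j(j+1)!\;x_1^{\,j}}{(1-x_1-x_2)^{j+2}}\;e_1 .$$
Theorem 3.4 gives (i), and shows that $\ell\in I(X)$.

On the line $x_2=-x_1$, the solution becomes Euler's series $\sum(-1)^j(j+1)!\,x_1^j$, which diverges. By Addendum 3.5, no convergent invariant of $X$ has linear part $\ell$. This proves (ii).

An isomorphism $\mathrm{Def}_X\to\mathrm{Def}_{X'}$ identifies $I(X')$ with $I(X)$. If it is convergent, it pulls convergent invariants back to convergent invariants. Every element of $I(X')$ is the linear part of a convergent invariant, so the same would hold for $\ell\in I(X)$. This contradicts (ii). ∎

The same construction separates analytic invariants from algebraic ones. Take $n=m=1$ and $\mathcal D=2+x\,d/dx$. The unique solution of (3.1) is
$$h=\sum_{j\ge0}\frac{j+1}{j+2}\,x^j\,e_1=\Bigl(\frac1{1-x}+\frac{x+\log(1-x)}{x^2}\Bigr)e_1 ,$$
which is convergent and transcendental. By Addendum 3.5, the variety $X_{\mathcal D}$ has a convergent invariant with linear part $\ell$, but no algebraic one.

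## References

1. J. Alper, J. Hall and D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. **191** (2020), 675–738.
2. M. Artin, *On the solutions of analytic equations*, Invent. Math. **5** (1968), 277–291.
3. M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS **36** (1969), 23–58.
4. R. Bandiera, M. Manetti and F. Meazzini, *Deformations of polystable sheaves on surfaces: quadraticity implies formality*, arXiv:1902.06486.
5. S. Barannikov and M. Kontsevich, *Frobenius manifolds and formality of Lie algebras of polyvector fields*, Internat. Math. Res. Notices (1998), no. 4, 201–215.
6. R. Bott, *Homogeneous vector bundles*, Ann. of Math. **66** (1957), 203–248.
7. M. Demazure, *Automorphismes et déformations des variétés de Borel*, Invent. Math. **39** (1977), 179–186.
8. J. Denef and L. Lipshitz, *Power series solutions of algebraic differential equations*, Math. Ann. **267** (1984), 213–238.
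9. W. Goldman and J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHÉS **67** (1988), 43–96.
10. E. Horikawa, *On deformations of holomorphic maps III*, Math. Ann. **222** (1976), 275–282.
11. J. Huebschmann and J. Stasheff, *Formal solution of the master equation via HPT and deformation theory*, Forum Math. **14** (2002), 847–868.
12. D. Kaledin, *Some remarks on formality in families*, Mosc. Math. J. **7** (2007), 643–652.
13. J. Lurie, *Derived algebraic geometry X: Formal moduli problems*, 2011.
14. M. Manetti, *On some formality criteria for DG-Lie algebras*, J. Algebra **438** (2015), 90–118; corrected version, arXiv:1310.3048.
15. M. Manetti and G. Rossetti, *Some examples of DG-Lie formality transfer*, arXiv:2601.19698.
16. C. Manolescu and N. Rozenblyum, *Undecidability problems for semifree DG algebras*, arXiv:2605.08122.
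17. Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.
18. N. Mnëv, *The universality theorems on the classification problem of configuration varieties and convex polytopes varieties*, Lecture Notes in Math. **1346** (1988), 527–543.
19. J. P. Pridham, *Unifying derived deformation theories*, Adv. Math. **224** (2010), 772–826.
20. M. Schlessinger and J. Stasheff, *Deformation theory and rational homotopy type*, arXiv:1211.1647.
21. R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. **164** (2006), 569–590.
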